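\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Iso}{\mathrm{Iso}}
\newcommand{\sH}{\mathrm{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\acts}{\curvearrowright}

\begin{document}

\title[Smooth realization for locally finite groups]{The smooth realization problem for actions of locally finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

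\begin{abstract}
We solve the smooth realization problem for countable locally finite groups. If such a group acts faithfully by diffeomorphisms of some closed connected manifold, then each of its free probability-measure-preserving actions is isomorphic to a smooth volume-preserving action. No other countably infinite group has this property. For $\Q/\Z$ we prove that every free ergodic action has a real-analytic, area-preserving, minimal and uniquely ergodic model on the two-torus. In particular, a group which is not virtually cyclic can act smoothly with positive entropy, and a smooth action of an abelian group can have infinite entropy.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a countable group and let $G \acts (X,\mu)$ be a probability-measure-preserving (p.m.p.) action on a standard probability space. The action is \emph{free} if the fixed point set of each $g \neq 1_G$ is null. Let $r \in \{\infty,\omega\}$, let $M$ be a closed connected $C^r$ manifold, and let $m$ be a probability measure on $M$ with a positive $C^r$ density. We write $\Diff^r(M,m)$ for the group of $C^r$ diffeomorphisms preserving $m$. A \emph{$C^r$ model} of the action on $(M,m)$ is a homomorphism $\rho : G \to \Diff^r(M,m)$ for which $G \acts (M,m)$ is measurably isomorphic to $G \acts (X,\mu)$.

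The smooth realization problem asks which actions have smooth models. For flows and single transformations it goes back to von Neumann \cite{vN}; see \cite{FK} for a survey. The basic obstruction is entropy. Kushnirenko proved that a diffeomorphism has finite entropy \cite{Ku}. For $\Z^k$ with $k \geq 2$ the entropy must vanish, and Katok and Thouvenot showed that even some zero entropy actions have no smooth model \cite{KT}. The main positive results come from the conjugation method of Anosov and Katok \cite{AK}, which realizes special classes of zero entropy transformations, such as the circular systems of Foreman and Weiss \cite{FW}. Much more is possible with homeomorphisms: Lind and Thouvenot realized every ergodic transformation of finite entropy by an area-preserving homeomorphism of $\T^2$ \cite{LT}.

Two questions arise when $G$ is allowed to vary. Is there an infinite group all of whose free actions have smooth models? And can an infinite group which is not virtually cyclic act smoothly with positive entropy? Kushnirenko's argument, which we recall in Section \ref{sec:ent}, gives negative answers as soon as $G$ has an infinite finitely generated subgroup. It leaves open the case where $G$ is \emph{locally finite}, meaning that all of its finitely generated subgroups are finite. We show that in this case entropy is no obstruction at all.

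The fixed point set of a diffeomorphism of finite order is a finite union of closed submanifolds. We call a smooth action of a locally finite group \emph{reflection-free} if, for every $g \neq 1_G$, all of these submanifolds have codimension at least two. Empty fixed point sets are allowed. Every faithful orientation-preserving action is reflection-free, and so is the diagonal action on $M \times M$ obtained from any faithful action on $M$.

\begin{thm} \label{intro:main}
Let $G$ be a countably infinite locally finite group, let $\dim M \geq 2$, and let $\rho_0 : G \to \Diff^r(M,m)$ be reflection-free. Then every free p.m.p.\ action of $G$ has a $C^r$ model $\rho$ on $(M,m)$. Moreover, $\rho$ can be chosen so that on each finite subgroup of $G$ it is conjugate to $\rho_0$ in $\Diff^r(M,m)$.
\end{thm}

A faithful smooth action of a locally finite group on a connected manifold is automatically free with respect to $m$. So Theorem \ref{intro:main} gives a necessary and sufficient condition.

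\begin{cor} \label{intro:iff}
Let $G$ be a countably infinite locally finite group and let $M$ be orientable with $\dim M \geq 2$. A faithful p.m.p.\ action of $G$ has an orientation-preserving $C^r$ model on $(M,m)$ if and only if it is free and $G$ embeds in the orientation-preserving subgroup of $\Diff^r(M,m)$.
\end{cor}

For example, every free action of $\Q/\Z$, or of a Pr\"ufer group $\Z[1/p]/\Z$, has a real-analytic area-preserving model on the two-sphere.

When $\rho_0$ has no fixed points we can also control every orbit. A continuous action is \emph{strictly ergodic} if it is minimal and has exactly one invariant Borel probability measure. Jewett and Krieger proved that every ergodic transformation has a strictly ergodic topological model \cite{Je,Kr}; see \cite{We} for extensions. In Section \ref{sec:strict} we prove a smooth form of their theorem.

\begin{thm} \label{intro:strict}
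In the setting of Theorem \ref{intro:main}, suppose that $\rho_0(g)$ has no fixed point for any $g \neq 1_G$. Then every free ergodic p.m.p.\ action of $G$ has a strictly ergodic $C^r$ model on $(M,m)$.
\end{thm}

Taking $\rho_0$ to be an action by translations, we obtain the following.

\begin{cor} \label{intro:torus}
Let $G$ be an infinite subgroup of $(\Q/\Z)^2$. Every free ergodic p.m.p.\ action of $G$ is isomorphic to a strictly ergodic action by real-analytic area-preserving diffeomorphisms of $\T^2$. In particular, for every $h \in (0,\infty]$ there is such an action which is isomorphic to a Bernoulli shift of entropy $h$.
\end{cor}

By contrast, Katok proved that a $C^2$ surface diffeomorphism of positive entropy has periodic points, and hence is never minimal \cite{Ka}. Herman constructed a minimal diffeomorphism of positive entropy in dimension four \cite{He}. B\'eguin, Crovisier and Le Roux constructed strictly ergodic homeomorphisms of $\T^2$ with positive entropy \cite{BCL}.

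In Section \ref{sec:ent} we combine Theorem \ref{intro:main} with the entropy bound to answer the first question above for all countable groups.

\begin{thm} \label{intro:groups}
For a countably infinite group $G$ the following are equivalent:
\begin{enumerate}
\item[\rm (i)] there is one closed connected manifold on which every free p.m.p.\ action of $G$ has a $C^\infty$ model;
\item[\rm (ii)] the Bernoulli shift $G \acts ([0,1]^G, \mathrm{Leb}^G)$ has a $C^\infty$ model on some closed connected manifold;
\item[\rm (iii)] $G$ is locally finite and acts faithfully by $C^\infty$ diffeomorphisms on some closed connected manifold.
\end{enumerate}
An abelian $G$ satisfies these conditions if and only if it embeds in $(\Q/\Z)^k$ for some $k$.
\end{thm}

Our construction is a form of the Anosov--Katok method \cite{AK}: the action is conjugated repeatedly by diffeomorphisms which commute with larger and larger finite groups. In the usual form of that method the generators must converge in the smooth topology, and this severely limits the dynamics of the limit. Here each group element stops changing after finitely many steps, so only the measurable isomorphisms need to converge. Theorem \ref{intro:main} thereby reduces to a density theorem for centralizers of finite groups, proved in Section \ref{sec:cent}. Local finiteness is essential to the argument, and we obtain nothing new for $G = \Z$.

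\begin{rem}
Theorem \ref{intro:main}, with its last assertion, fails if reflections are allowed. Let $G = (\Q/\Z) \rtimes \Z/2$ act on the sphere by rotations about an axis and reflections in planes containing that axis. Suppose that $\rho$ is conjugate to this action in $\Diff^r(M,m)$ on every finite subgroup. Fix a reflection $s$ and let $A$ be one of the two sides of the fixed circle of $\rho(s)$. Inside the dihedral group generated by $s$ and $1/n$ one computes $m(A \triangle \rho(1/n) A) = 2/n$ for $n \geq 2$. Thus $\rho$ is not mixing.
\end{rem}

\section{Preliminaries} \label{sec:prelim}

We put $d = \dim M$, and until Section \ref{sec:ent} we assume $d \geq 2$. Measurable sets and maps are identified when they agree almost everywhere. The group $\Aut(M,m)$ of measure-preserving bijections carries the weak topology, which coincides with the topology of convergence in measure and makes it a Polish group.

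Let $(X,\mu)$ be standard and non-atomic, and let $\Iso(X,M)$ be the set of measure space isomorphisms $X \to M$. Fix dense sequences $(E_i)_{i \geq 1}$ and $(F_i)_{i \geq 1}$ in the measure algebras of $M$ and $X$. Then
$$D(\psi,\psi') = \sum_{i \geq 1} 2^{-i} \Big( \mu(\psi^{-1} E_i \triangle \psi'^{-1} E_i) + m(\psi F_i \triangle \psi' F_i) \Big)$$
is a complete metric for the weak topology on $\Iso(X,M)$. Composition with automorphisms on either side is continuous. If $h \in \Aut(M,m)$ is the identity outside a set of measure $t$, then
\begin{equation} \label{eqn:support}
D(h\psi,\psi) \leq 2t.
\end{equation}

Let $K \leq \Diff^r(M,m)$ be finite. By averaging, $K$ preserves a Riemannian metric. As $M$ is connected, the fixed point set of a non-identity element is then a finite union of closed submanifolds of positive codimension. Hence the set $M_K$ of points with trivial stabilizer is open and conull. If $K$ is reflection-free, then $M_K$ is also connected.

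We say that $A \subseteq M$ is \emph{$K$-free} if its translates $kA$, $k \in K$, are pairwise disjoint. A free p.m.p.\ action of a finite group has a measurable fundamental domain. Consequently, any two free p.m.p.\ actions of a finite group on standard non-atomic spaces are isomorphic.

A \emph{ball} in a $d$-manifold is a smoothly embedded closed $d$-dimensional disc. We will use the following standard consequence of Moser's theorem \cite{Mo}, versions of which already appear in \cite{AK}. A proof is given in Appendix \ref{sec:balls}.

\begin{lem} \label{lem:balls}
Let $N$ be a connected manifold without boundary, of dimension at least two, with a smooth positive density $v$. Let $B_1,\ldots,B_p$ be pairwise disjoint balls, and let $B_1',\ldots,B_p'$ be pairwise disjoint balls with $v(B_i') = v(B_i)$. Then there is a smooth, compactly supported, time-dependent, divergence-free vector field on $N$ whose time-one map sends each $B_i$ onto $B_i'$.
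\end{lem}

\section{Centralizers of finite groups} \label{sec:cent}

Throughout this section $K \leq \Diff^r(M,m)$ is a finite reflection-free group. Let $\cZ(K)$ be its centralizer in $\Aut(M,m)$. Let $\cD(K) \leq \cZ(K)$ be the group of time-one maps of $C^\infty$, time-dependent, $K$-invariant, divergence-free vector fields. We first dispose of the difference between the smooth and analytic categories.

\begin{lem} \label{lem:analytic}
Every $h \in \cD(K)$ is a uniform limit of elements of $\Diff^r(M,m)$ which commute with $K$.
\end{lem}

\begin{proof}
Only the case $r = \omega$ needs proof. The manifold $M$ has an analytic Riemannian metric \cite{Gr}, and after an analytic conformal change its volume is $m$. This metric identifies divergence-free vector fields with coclosed $1$-forms. The spectral projections of the Hodge Laplacian preserve coclosed forms, and its eigenforms are analytic by elliptic regularity.

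Let $Y_t$ generate $h$. Truncate the eigenfunction expansion of $Y_t$ and then average over $K$. The resulting fields are analytic in the space variable, divergence-free and $K$-invariant. They converge to $Y_t$ in $C^1$, uniformly in $t$. Their time-one maps have the required properties.
\end{proof}

For trivial $K$ the next proposition is a classical approximation theorem; compare \cite{AK,BG}. For general $K$ one must also control which point of a $K$-orbit is reached, and this is where the connectedness of $M_K$ is used.

\begin{prop} \label{prop:dense}
The elements of $\Diff^r(M,m)$ which commute with $K$ are dense in $\cZ(K)$.
\end{prop}

\begin{proof}
Let $\cC$ be the closure of $\cD(K)$ in $\Aut(M,m)$. It is a closed subgroup of $\cZ(K)$, and by Lemma \ref{lem:analytic} it is enough to prove that $\cC = \cZ(K)$. Call $V \subseteq M_K$ a \emph{box} if $V$ is open, $K$-free, and admits a volume-preserving diffeomorphism onto an open cube in $\R^d$. Countably many boxes cover $M_K$.

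\emph{Step 1. If $V$ is a box, and $\phi \in \cZ(K)$ preserves $V$ and is the identity outside $KV$, then $\phi \in \cC$.}

Identify $V$ with a cube. The restriction of $\phi$ to $V$ is a limit in measure of maps which permute, by translations, the cells of finer and finer regular grids \cite{Ha}. Fix such a permutation. Inside the cells choose balls, all translates of one another, which fill as large a proportion of the volume as we wish. Lemma \ref{lem:balls}, applied in $V$, provides a vector field whose time-one map permutes these balls in the prescribed way. On the balls, this map differs from the permutation of cells by at most the diameter of a cell. Since $V$ is $K$-free, the field extends to a $K$-invariant field on $M$ which vanishes outside $KV$. This proves Step 1.

Suppose that $A$ and $A'$ are $K$-free Borel sets with $KA \cap KA' = \varnothing$. Any measure-preserving bijection $A \to A'$ extends uniquely to an involution in $\cZ(K)$ which is the identity outside $KA \cup KA'$. We call such an involution a \emph{swap} of $A$ and $A'$.

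\emph{Step 2. Every swap belongs to $\cC$.}

Let $\tau$ be a swap of $A$ and $A'$. A countable partition of $A$ expresses $\tau$ as a convergent product of swaps with disjoint supports. So we may assume that each of $A$ and $A'$ lies in a box. Since $M_K$ is connected, there are boxes $V_1,\ldots,V_l$ with $A \subseteq V_1$, $A' \subseteq V_l$, and $V_i \cap V_{i+1} \neq \varnothing$ for $i < l$. Partitioning $A$ once more, we may assume that
$$(|K|+1) \cdot m(A) < m(V_i \cap V_{i+1}) \quad \text{for all } i < l.$$
Put $A_1 = A$ and choose $A_{i+1} \subseteq (V_i \cap V_{i+1}) \setminus KA'$ of measure $m(A)$. Both $A_i$ and $A_{i+1}$ lie in $V_i \setminus KA'$, so some automorphism of that set sends $A_i$ onto $A_{i+1}$. Extend it equivariantly, and by the identity elsewhere, to a map $g_i$. Step 1 gives $g_i \in \cC$.

The product $g = g_{l-1} \cdots g_1$ sends $A$ onto $A_l$ and fixes $KA'$ pointwise. Therefore $g \tau g^{-1}$ is a swap of the two subsets $A_l$ and $A'$ of $V_l$. It belongs to $\cC$ by Step 1, and hence so does $\tau$.

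\emph{Step 3. Products of swaps are dense in $\cZ(K)$.}

Fix $\phi \in \cZ(K)$ and $p \geq 3$. Divide a fundamental domain for $K$ into sets $P_1,\ldots,P_p$ of equal measure. We construct $\phi_0 = \phi, \phi_1, \ldots, \phi_{p-2}$ so that $\phi_i$ is the identity on $KP_1 \cup \cdots \cup KP_i$ and $\phi_i \phi^{-1}$ is a product of swaps.

Suppose that $\phi_{i-1}$ is given, with $i \leq p-2$. The set $Q = \phi_{i-1}(P_i)$ is $K$-free and misses $KP_1 \cup \cdots \cup KP_{i-1}$. The invariant set $KP_1 \cup \cdots \cup KP_i \cup KQ$ has measure at most $1 - 1/p$. So its complement contains a $K$-free set $E$ with $m(E) = m(P_i)$. Let $\tau$ be a swap of $Q$ and $E$. Let $\tau'$ be the swap of $E$ and $P_i$ extending the inverse of $\tau \phi_{i-1} : P_i \to E$. Then $\phi_i = \tau' \tau \phi_{i-1}$ is as required.

As $\phi_{p-2}$ is the identity outside a set of measure $2/p$, the map $\phi$ agrees with a product of swaps outside a set of that measure. Letting $p$ tend to infinity finishes Step 3, and with it the proof.
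\end{proof}

\section{Construction of smooth models} \label{sec:models}

Fix $G$ and $\rho_0$ as in Theorem \ref{intro:main}, and fix a free p.m.p.\ action $\sigma$ of $G$ on $(X,\mu)$. Since $G$ is infinite, $\mu$ is non-atomic.

\begin{defn}
A \emph{stage} is a triple $(K,\rho,\psi)$ in which $K \leq G$ is finite, $\rho : G \to \Diff^r(M,m)$ is a conjugate of $\rho_0$ by an element of $\Diff^r(M,m)$, and $\psi \in \Iso(X,M)$ satisfies
$$\psi \circ \sigma(g) = \rho(g) \circ \psi \quad \text{for all } g \in K.$$
A stage $(K',\rho',\psi')$ \emph{extends} $(K,\rho,\psi)$ if $K \leq K'$ and $\rho'(g) = \rho(g)$ for all $g \in K$.
\end{defn}

For any $\psi_0 \in \Iso(X,M)$, the triple $(\{1_G\},\rho_0,\psi_0)$ is a stage.

\begin{lem} \label{lem:extend}
Let $(K,\rho,\psi)$ be a stage, let $K' \geq K$ be a finite subgroup of $G$, and let $\epsilon > 0$. Then $(K,\rho,\psi)$ has an extension $(K',\rho',\psi')$ with $D(\psi',\psi) < \epsilon$.
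\end{lem}

\begin{proof}
The restrictions of $\sigma$ and $\rho$ to $K'$ are both free, so some $\chi \in \Iso(X,M)$ intertwines them. Both $\psi$ and $\chi$ are $K$-equivariant, and therefore $\psi \chi^{-1}$ commutes with $\rho(K)$. The group $\rho(K)$ is reflection-free. By Proposition \ref{prop:dense} there is $h \in \Diff^r(M,m)$, commuting with $\rho(K)$, so close to $\psi \chi^{-1}$ that $D(h\chi,\psi) < \epsilon$. Put $\rho' = h \rho h^{-1}$ and $\psi' = h \chi$.
\end{proof}

\begin{lem} \label{lem:limit}
Let $(K_n,\rho_n,\psi_n)$ be stages, each extending the previous one, with $\bigcup_n K_n = G$ and $\sum_n D(\psi_{n+1},\psi_n) < \infty$. Then $\sigma$ has a $C^r$ model $\rho$ on $(M,m)$ which agrees with $\rho_n$ on $K_n$ for every $n$.
\end{lem}

\begin{proof}
For $g \in K_n$ put $\rho(g) = \rho_n(g)$. This does not depend on $n$, and it defines a homomorphism $G \to \Diff^r(M,m)$. By completeness, $\psi_n$ converges to some $\psi \in \Iso(X,M)$. For fixed $g$ we have $\psi_n \circ \sigma(g) = \rho(g) \circ \psi_n$ for all large $n$. Passing to the limit gives $\psi \circ \sigma(g) = \rho(g) \circ \psi$.
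\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:main}]
Write $G$ as the union of finite subgroups $\{1_G\} = K_0 \leq K_1 \leq \cdots$. Starting from $(K_0,\rho_0,\psi_0)$, apply Lemma \ref{lem:extend} repeatedly with $\epsilon = 2^{-n}$, and then apply Lemma \ref{lem:limit}. Every finite subgroup lies in some $K_n$, and there $\rho$ agrees with the conjugate $\rho_n$ of $\rho_0$.
\end{proof}

\section{Strictly ergodic models} \label{sec:strict}

The stages built so far give no information about orbits which lie in a set of small measure. To prove Theorem \ref{intro:strict} we will spread such a set thinly over all orbits. We begin with a general position lemma.

\begin{lem} \label{lem:skeleton}
Let $p : N \to N'$ be a finite smooth covering of closed $d$-manifolds. Then $N$ has smooth triangulations of arbitrarily small mesh whose $(d-1)$-skeleton has an open neighborhood meeting each fiber of $p$ in at most $d$ points.
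\end{lem}

\begin{proof}
Let $P \subseteq N^{d+1}$ be the set of tuples of distinct points lying in a common fiber. It is a compact $d$-dimensional manifold, possibly empty. Since the points of each tuple are distinct, there are finitely many smooth vector fields $Y_1,\ldots,Y_s$ on $N$ whose diagonal actions span the tangent space of $N^{d+1}$ at every point of $P$. For $u \in \R^s$ let $g_u$ be the time-one map of $\sum u_i Y_i$. On a small neighborhood $U$ of $0$, the map
$$U \times P \to N^{d+1}, \qquad (u,x_0,\ldots,x_d) \mapsto (g_u x_0,\ldots,g_u x_d)$$
is a submersion.

Take a smooth triangulation of small mesh, with $(d-1)$-skeleton $\Sigma$. The set $\Sigma^{d+1}$ is a finite union of submanifolds of codimension at least $d+1$. Its preimage in $U \times P$ is thus a finite union of submanifolds of dimension at most $s-1$, and so it projects to a null subset of $U$. Choose a small $u$ outside this null set, and transport the triangulation by $g_u^{-1}$. The new skeleton $\Sigma'$ satisfies $(\Sigma')^{d+1} \cap P = \varnothing$. By compactness, the same holds with a neighborhood of $\Sigma'$ in place of $\Sigma'$.
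\end{proof}

\begin{lem} \label{lem:spread}
Let $0 < \epsilon < 1$, and let $L \leq K \leq \Diff^r(M,m)$ be finite groups such that $M_K = M$ and $[K:L] \geq d/\epsilon$. Let $O \subseteq M$ be open and $L$-invariant with $m(O) > 1 - \epsilon/16$. Then there are $h \in \cD(L)$ and a compact set $C \subseteq M$ such that:
\begin{enumerate}
\item[\rm (i)] $h$ is the identity outside a set of measure at most $3\epsilon$;
\item[\rm (ii)] $h(C) \subseteq O$;
\item[\rm (iii)] $C$ contains at least a proportion $1 - 2\epsilon$ of every $K$-orbit.
\end{enumerate}
\end{lem}

\begin{proof}
Put $q = [K:L]$ and $\delta = \epsilon/16$. We work in the closed connected manifold $N = M/L$, and we keep the names $m$ and $O$ for their images in $N$. The natural map $p : N \to M/K$ is a $q$-sheeted covering, whose fibers are the images of the $K$-orbits. A Borel subset of $N$ which meets every fiber in at most $j$ points has measure at most $j/q$. Let $Z = N \setminus O$. This set is compact and $m(Z) < \delta$.

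We first reserve some room inside $O$. Choose finitely many disjoint balls in $M/K$ of total measure greater than $3/4$. Each is covered by $q$ disjoint sheets. Over each ball select the $\lfloor \epsilon q \rfloor$ sheets whose intersections with $O$ have the largest measure, and let $Y$ be the union of the selected sheets. Since $\epsilon q \geq 2$,
$$m(Y \cap O) \geq \frac{\lfloor \epsilon q \rfloor}{q} \Big( \frac34 - \delta \Big) \geq \frac{\epsilon}{4} = 4 \delta.$$
The boundary of $Y$ is null. So $Y \cap O$ contains disjoint balls $R_1,\ldots,R_t$ of total measure greater than $3\delta$. Slightly enlarging the balls in $M/K$ gives an open neighborhood $Y'$ of $Y$ which meets each fiber in at most $\epsilon q$ points.

Apply Lemma \ref{lem:skeleton} with a mesh so small that:
\begin{itemize}
\item every simplex meeting $Y$ lies in $Y'$;
\item the simplices meeting $Z$ have total measure less than $2\delta$;
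\item every simplex has measure less than $\delta/t$.
\end{itemize}
Let $W$ be the resulting neighborhood of the skeleton. In the interior of each $d$-simplex which misses $Y$, choose a ball containing the part of that simplex outside $W$. Call this ball \emph{bad} if the simplex meets $Z$, and \emph{good} otherwise. Let $C_0$ be the union of the good and bad balls. Then $N \setminus C_0 \subseteq Y' \cup W$, so each fiber has at most $\epsilon q + d \leq 2 \epsilon q$ points outside $C_0$. The preimage $C$ of $C_0$ in $M$ therefore satisfies (iii).

The good balls already lie in $O$. We will move the bad balls into $R_1 \cup \cdots \cup R_t$. Assign bad balls to $R_1$ for as long as their total measure stays below $m(R_1)$, then continue with $R_2$, and so on. At most $\delta/t$ of the measure of each $R_j$ is wasted. Since the bad balls have total measure less than $2\delta$, all of them get assigned. We can now choose, in the interiors of the $R_j$, pairwise disjoint target balls with the same measures as the bad balls.

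The complement of the good balls is a connected open subset of $N$, because $d \geq 2$. It contains the bad balls, and it contains their targets since these lie in $Y$. Lemma \ref{lem:balls} gives a divergence-free field, compactly supported in this open set, whose time-one map sends each bad ball onto its target. Extend the field by zero and lift it to $M$. Let $h \in \cD(L)$ be the time-one map of the lift. Then (ii) holds. Finally, the lifted field vanishes over the good balls, and the complement of these balls has measure at most
$$m(Y') + m(W) + 2\delta \leq \epsilon + d/q + 2\delta \leq 3\epsilon.$$
This proves (i).
\end{proof}

We return to the notation of Section \ref{sec:models}. Assume now that $\sigma$ is ergodic and that $\rho_0(g)$ has no fixed point for $g \neq 1_G$. For an action $\rho$ and a finite subgroup $K$, write
$$A^\rho_K f = \frac{1}{|K|} \sum_{g \in K} f \circ \rho(g).$$

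\begin{prop} \label{prop:uniform}
Let $(K,\rho,\psi)$ be a stage, let $F \subseteq G$ be finite, let $f : M \to [-1,1]$ be continuous, and let $0 < \epsilon < 1$. Then there is an extension $(K',\rho',\psi')$ with $F \subseteq K'$, $D(\psi',\psi) < 8\epsilon$, and
$$\sup_{x \in M} \Big| A^{\rho'}_{K'} f(x) - \int f \, dm \Big| \leq 5 \epsilon.$$
\end{prop}

\begin{proof}
Put $c = \int f \, dm$. For finite $L \leq G$, the operator $A^\sigma_L$ is the conditional expectation onto the $\sigma(L)$-invariant sets. By ergodicity and the reverse martingale theorem, there is a finite subgroup $L$ containing $K \cup F$ with
$$\| A^\sigma_L (f \circ \psi) - c \|_1 < \epsilon^2/16.$$
Choose a finite subgroup $K' \geq L$ with $[K':L] \geq d/\epsilon$. By Lemma \ref{lem:extend} there is an extension $(K',\rho_1,\psi_1)$ with $D(\psi_1,\psi) < \epsilon$ and with $\psi_1$ so close to $\psi$ that the displayed inequality also holds for $\psi_1$. Since $\psi_1$ is $L$-equivariant, we get $\|A^{\rho_1}_L f - c\|_1 < \epsilon^2/16$. The open $\rho_1(L)$-invariant set
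$$O = \{ x \in M : |A^{\rho_1}_L f(x) - c| < \epsilon \}$$
therefore has measure greater than $1 - \epsilon/16$.

Apply Lemma \ref{lem:spread} to $\rho_1(L) \leq \rho_1(K')$ and $O$, obtaining $h_0$ and $C$. By (\ref{eqn:support}) we have $D(h_0 \psi_1,\psi_1) \leq 6\epsilon$. As $C$ is compact and $O$ is open, Lemma \ref{lem:analytic} yields $h \in \Diff^r(M,m)$, commuting with $\rho_1(L)$, such that $h(C) \subseteq O$ and $D(h\psi_1,\psi_1) < 7\epsilon$. Put $\rho' = h \rho_1 h^{-1}$ and $\psi' = h\psi_1$. Then $(K',\rho',\psi')$ is a stage, $\rho'$ agrees with $\rho_1$ on $L \geq K$, and $D(\psi',\psi) < 8\epsilon$.

Every $\rho'(K')$-orbit is the image under $h$ of a $\rho_1(K')$-orbit, so a proportion at least $1 - 2\epsilon$ of it lies in $O$. It is also a disjoint union of $\rho_1(L)$-orbits. The average of $f$ over one of these is within $\epsilon$ of $c$ if it lies in $O$, and within $2$ of $c$ in any case. Hence the average over the whole orbit is within $\epsilon + 4\epsilon$ of $c$.
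\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:strict}]
Choose a sequence $(f_n)_{n \geq 1}$ which is dense among the continuous functions $M \to [-1,1]$ and in which each term occurs infinitely often. Proposition \ref{prop:uniform} produces successive extensions $(K_n,\rho_n,\psi_n)$ with $\bigcup_n K_n = G$, with $D(\psi_n,\psi_{n-1}) < 8 \cdot 2^{-n}$, and with
$$\Big\| A^{\rho_n}_{K_n} f_n - \int f_n \, dm \Big\|_\infty \leq 5 \cdot 2^{-n}.$$
Let $\rho$ be the model given by Lemma \ref{lem:limit}. It agrees with $\rho_n$ on $K_n$. So every $\rho$-invariant probability measure $\nu$ satisfies
$$\Big| \int f_n \, d\nu - \int f_n \, dm \Big| = \Big| \int A^{\rho_n}_{K_n} f_n \, d\nu - \int f_n \, dm \Big| \leq 5 \cdot 2^{-n}$$
for all $n$. It follows that $\nu = m$. Since $G$ is amenable, every nonempty closed invariant set carries an invariant probability measure. That measure is $m$, which has full support. Thus $\rho$ is minimal.
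\end{proof}

\section{Entropy and the groups with universal models} \label{sec:ent}

For a finite partition $\alpha$ and a finite set $F \subseteq G$, let $\alpha^F = \bigvee_{g \in F} g^{-1} \alpha$, and let $\sH$ denote Shannon entropy. The \emph{naive entropy} of a p.m.p.\ action is
$$\sup_\alpha \ \inf_{F \neq \varnothing} \ \frac{1}{|F|} \cdot \sH(\alpha^F);$$
see \cite{Bo,Bu}. It is an isomorphism invariant, and for amenable $G$ it equals the Kolmogorov--Sinai entropy \cite{DFR}. The shift on $([0,1]^G,\mathrm{Leb}^G)$ has infinite naive entropy, as one sees from partitions depending on a single coordinate.

The next proposition is the familiar counting argument of \cite{Ku,KT}. We include it in order to identify exactly the groups to which it applies.

\begin{prop} \label{prop:entropy}
Let $G$ be a countable group which is not locally finite. Every action $G \to \Diff^\infty(M,m)$ has finite naive entropy. If $G$ is not virtually cyclic, then this entropy is zero.
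\end{prop}

\begin{proof}
Fix a Riemannian metric on $M$, a finite partition $\alpha$, and $t > 0$. Choose a compact subset of each atom of $\alpha$ so that their union $P$ satisfies
$$\sH(\{P, M \setminus P\}) + m(M \setminus P) \cdot \log |\alpha| < t.$$
Let $0 < \eta < 1$ be less than the distance between any two of these compact sets. Suppose that every element of $F$ acts with Lipschitz constant at most $\Lambda \geq 1$. There is a partition $\beta$ of $M$ into at most $c_M (\Lambda/\eta)^d$ sets of diameter less than $\eta/\Lambda$. For $g \in F$, if $g x \in P$ then the atom of $\beta$ containing $x$ determines the atom of $\alpha$ containing $gx$. Hence $\sH(g^{-1}\alpha \mid \beta) < t$, and
\begin{equation} \label{eqn:count}
\sH(\alpha^F) \leq d \log \Lambda + c + t |F|,
\end{equation}
where $c$ does not depend on $F$ or $\Lambda$.

By assumption $G$ has an infinite finitely generated subgroup $H$. If $H$ is not virtually cyclic, then its word balls $B_n$ satisfy $\limsup |B_n|/n = \infty$ \cite{Ju}. For $F = B_n$ we can take $\log \Lambda = O(n)$. So (\ref{eqn:count}) shows that the naive entropy is zero.

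Otherwise $G$ has an element $a$ of infinite order. Let $\lambda \geq 1$ be a Lipschitz constant for $a$, and let $g_1,\ldots,g_k$ lie in distinct left cosets of $\langle a \rangle$. The set $F = \{ g_i a^j : 1 \leq i \leq k, \ 0 \leq j < n \}$ has $kn$ elements, and we can take $\log \Lambda = n \log \lambda + O(1)$. By (\ref{eqn:count}), the naive entropy is at most $(d \log \lambda)/k$. This bound is finite. If $G$ is not virtually cyclic, then $k$ can be arbitrarily large.
\end{proof}

The last ingredient is that preserving a volume places no further restriction on a locally finite group of diffeomorphisms.

\begin{lem} \label{lem:volume}
If a countable locally finite group $G$ embeds in $\Diff^\infty(M)$, then it embeds in $\Diff^\infty(M,m)$.
\end{lem}

\begin{proof}
Write $G$ as the union of finite subgroups $\{1_G\} = K_0 \leq K_1 \leq \cdots$. Suppose that $\rho_n$ is a faithful smooth action of $G$ such that $\rho_n(K_n)$ preserves $m$. Let $m'$ be the average of $m$ over $\rho_n(K_{n+1})$. Both $m$ and $m'$ are $\rho_n(K_n)$-invariant. So in Moser's construction \cite{Mo}, recalled in the appendix, we may average the solution of the divergence equation over $\rho_n(K_n)$. This gives a diffeomorphism $h$ which commutes with $\rho_n(K_n)$ and satisfies $h_* m' = m$.

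The action $\rho_{n+1} = h \rho_n h^{-1}$ agrees with $\rho_n$ on $K_n$, and $\rho_{n+1}(K_{n+1})$ preserves $m$. For each $g$ the sequence $\rho_n(g)$ is eventually constant, and the eventual values define the required embedding.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:groups}]
The Bernoulli shift is free, so (i) implies (ii). It is also faithful and has infinite naive entropy, so (ii) implies (iii) by Proposition \ref{prop:entropy}.

Assume (iii). By Lemma \ref{lem:volume}, $G$ acts faithfully by volume-preserving diffeomorphisms on some $(M,m)$, and $\dim M \geq 1$ since $G$ is non-trivial. The diagonal action on $(M \times M, m \times m)$ is reflection-free. Now (i) follows from Theorem \ref{intro:main}.

Finally, let $G$ be abelian. A subgroup of $(\Q/\Z)^k$ is locally finite and acts faithfully on $\T^k$ by translations. Conversely, assume (iii). Mann and Su \cite{MS} bound the rank of an elementary abelian $p$-group acting faithfully on $M$ in terms of $\dim M$ and the sum of the mod $p$ Betti numbers of $M$. Since the integral homology of $M$ is finitely generated, this gives a bound $k$ which is independent of $p$. The divisible hull of the torsion group $G$ is then a direct sum of at most $k$ copies of $\Z[1/p]/\Z$ for each prime $p$. So $G$ embeds in $(\Q/\Z)^k$.
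\end{proof}

\appendix
\section{Moving balls by divergence-free fields} \label{sec:balls}

We first recall Moser's construction \cite{Mo}. Let $v$ and $v'$ be smooth positive densities on a connected manifold $N$, and suppose that $v - v'$ has compact support and integral zero. Then there is a compactly supported vector field $Y$ with $(\operatorname{div}_v Y) \, v = v - v'$. The time-one map $k$ of the time-dependent field
$$\frac{v}{(1-s) v + s v'} \cdot Y, \qquad 0 \leq s \leq 1,$$
satisfies $k^* v' = v$. If $v'$ depends smoothly on a parameter, with $v - v'$ supported in a fixed compact set, then $Y$ can be chosen to depend smoothly on that parameter, with support in a fixed compact set, and to vanish when $v' = v$.

\begin{proof}[Proof of Lemma \ref{lem:balls}]
Since $N$ is connected and has dimension at least two, the disc theorem and isotopy extension \cite[Chapter 8]{Hi} give a compactly supported isotopy $g_t$ with $g_0 = \mathrm{id}$ and $g_1(B_i) = B_i'$ for all $i$. Put $v_t = g_t^* v$. Choose fields $Y_t$ as above, with $(\operatorname{div}_v Y_t) \, v = v - v_t$ and $Y_0 = 0$.

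We have $v_1(B_i) = v(B_i') = v(B_i)$, so the flux of $Y_1$ through the sphere $\partial B_i$ is zero. Orient a neighborhood of $B_i$ and regard $v$ as a volume form there. The restriction of $\iota_{Y_1} v$ to $\partial B_i$ has integral zero, and hence it has a primitive $\beta_i$. Extend $\beta_i$ to a form supported near $\partial B_i$, and define a divergence-free field $Z_i$ by $\iota_{Z_i} v = d\beta_i$. After replacing $Y_t$ by $Y_t - t \sum_i Z_i$, we may assume that $Y_1$ is tangent to every $\partial B_i$.

Let $k_t$ be the diffeomorphism which Moser's construction produces from $Y_t$. Then $k_0 = \mathrm{id}$, $k_t^* v_t = v$, and $k_1(B_i) = B_i$. Thus $g_t k_t$ is a compactly supported isotopy of $v$-preserving diffeomorphisms, starting at the identity, whose final map sends each $B_i$ onto $B_i'$. Its generating vector field has the required properties.
\end{proof}

\end{document}
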